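\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\z{\mathfrak{z}}
\def\V{\mathcal{V}}
\def\T{\mathcal{T}}
\def\PP{\mathcal{P}}
\newcommand{\ns}[1]{{}^*\!#1}
\DeclareMathOperator{\st}{st}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title{An analytic Szemer\'edi theorem on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For arbitrary real analytic functions $\varphi_1,\dots,\varphi_k$ with $\varphi_i(x,0)=x$, we show that every subset of $[0,1]$ of measure $\varepsilon$ contains a pattern $\varphi_1(x,t),\dots,\varphi_k(x,t)$ with $t$ bounded below in terms of $\varepsilon$ and the $\varphi_i$. No curvature, independence or translation invariance is assumed. The statement is false for smooth functions. It follows from an inverse theorem for analytic multilinear forms with any number of functions and arbitrary resonances: the only obstructions to cancellation are nilsequences whose phases lie in a fixed finite-dimensional space of analytic functions.
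\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi_1,\dots,\varphi_k$ be real-valued functions that are real analytic near $[0,1]\times\{0\}\subset\R^2$ and satisfy $\varphi_i(x,0)=x$. We show that nothing more is needed for a Szemer\'edi theorem with a gap.

\begin{thm}\label{main}
For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon,\varphi_1,\dots,\varphi_k)>0$ such that every measurable $S\subset[0,1]$ with $|S|\ge\varepsilon$ contains a pattern
\begin{equation}\label{pattern}
\varphi_1(x,t),\ \dots,\ \varphi_k(x,t)\in S
\end{equation}
with $t>\delta$. Moreover, $t$ can be chosen so that \eqref{pattern} holds for a set of $x$ of measure at least $c(\varepsilon,k)>0$.
\end{thm}

The content of the theorem is that $\delta$ does not depend on $S$. For $\varphi_i=x+(i-1)t$ it is a form of Szemer\'edi's theorem \cite{Sz}. For $\varphi_i=x+P_i(t)$ with polynomials $P_i$, the existence of a gap follows from the work of Bergelson and Leibman \cite{BL}; see also \cite{BHMP}. Explicit gaps were obtained by Bourgain \cite{Bou} for $x,x+t,x+t^d$ and by Durcik, Guo and Roos \cite{DGR} for $x,x+t,x+P(t)$. Polynomials of distinct degrees are treated in \cite{CGL}, \cite{KMPW}, and certain non-polynomial three-point patterns in \cite{Kr}, \cite{HL}.

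The explicit results rest on smoothing inequalities, which say that the counting form is small when one of its arguments has high frequency. Smoothing fails if the pattern has a \emph{resonance}, that is, an identity $\sum_i\theta_i\circ\varphi_i=0$ in which not all $\theta_i$ are constant. Non-resonant forms in three functions were studied by Joly, M\'etivier and Rauch \cite{JMR} and by Christ \cite{Ch1}, who also treated four functions under auxiliary hypotheses \cite{Ch2}. The method of \cite{BL} allows resonances but requires polynomials. Theorem \ref{main} covers, for example,
\[
\{x,\ x+t,\ x+2t,\ x+\sin t\}\qquad\text{and}\qquad\{x+jt,\ x(1+t)^j:0\le j\le k\},
\]
which are resonant and are not of the form $x+P_i(t)$. Our proof uses compactness and gives no explicit value of $\delta$.

Analyticity cannot be replaced by smoothness. Choose smooth functions $\eta_0,\eta_1$ vanishing at $0$, with $\eta_e=3^{-j^2}$ on $[2^{-j-1},2^{-j}]$ whenever $j\equiv e \pmod 2$, and consider
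\[
x,\quad x+t,\quad x+2t+\eta_0(t),\quad x-t+\eta_1(t).
\]
If $2^{-J}\le t\le1$, then three of these points satisfy $y-2y'+y''=3^{-j^2}$ for some $j\le J$. They cannot all lie in $\{y\in[0,1]:\operatorname{dist}(3^{J^2}y/2,\Z)<1/8\}$, a set of measure $1/4$.

The proof also works in higher dimensions under a transversality condition.

\begin{defi}
Let $M\subset\R^l$ be open and connected and let $k\ge3$. Analytic submersions $\pi_1,\dots,\pi_k:M\to\R^n$ form a \emph{web} if for all $i\ne j$ the map $(\pi_i,\pi_j)$ is a submersion at some point.
\end{defi}

\begin{thm}\label{main-n}
Let $\varphi_1,\dots,\varphi_k$ be a web on a neighborhood of $[0,1]^n\times\{0\}\subset\R^n\times\R^{l-n}$ with $\varphi_i(x,0)=x$. Then the conclusion of Theorem \ref{main} holds for $S\subset[0,1]^n$, with every coordinate of $t$ greater than $\delta$.
\end{thm}

This contains Theorem \ref{main}. Indeed, if $n=1$ and $d\varphi_i\wedge d\varphi_j\equiv0$, then $\varphi_j$ is locally a function of $\varphi_i$, and setting $t=0$ shows that $\varphi_j=\varphi_i$. So we obtain a web by deleting repetitions and, if fewer than three maps remain, adding maps $x+at$.

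We deduce Theorem \ref{main-n} from an inverse theorem, which takes the place of smoothing. A \emph{nilmanifold} $G/\Gamma$ is the quotient of a connected, simply connected nilpotent Lie group by a lattice. We identify $G$ with its Lie algebra $\g$ by the exponential map. Enumerate the countably many nilmanifolds and give each a Riemannian metric. A \emph{nilsequence} $\Xi(g(x)\Gamma)$ has \emph{complexity at most $C$} if $G/\Gamma$ is among the first $C$ and $\Xi$ is $C$-Lipschitz with $|\Xi|\le1$.

\begin{thm}\label{inverse}
For every web there is a null set $\Sigma\subset\R^n$ with the following property. Let $m_*\in M$ satisfy $\pi_i(m_*)\notin\Sigma$ for all $i$. Then there are closed cubes $U$ centered at $m_*$ and $I_i$ with $\pi_i(U)\subset\operatorname{int}I_i$, and finite-dimensional spaces $\V_i$ of functions analytic near $I_i$, such that for every $w\in L^\infty(U)$ and $\delta>0$ the following holds with some $C$. If $|f_i|\le1$ and
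\[
\Big|\int_U w\prod_{i=1}^kf_i\circ\pi_i\Big|\ge\delta,
\]
then for each $i$ there is a nilsequence of complexity at most $C$, with $G$ of step at most $k-2$ and $g\in\V_i\otimes\g$, such that
\[
\Big|\int_{I_i}f_i(x)\,\overline{\Xi(g(x)\Gamma)}\,dx\Big|\ge C^{-1}.
\]
\end{thm}

For arithmetic progressions this is a continuous form of the inverse theorem of Green, Tao and Ziegler \cite{GTZ}, which we use. In general non-polynomial phases occur: the pattern $x,x+t,x+\log(2e^t-1)$ has a resonance in which every $\theta_i$ is a multiple of $e^x$.

The difficulty in Theorem \ref{inverse} is that the $f_i$ may oscillate at arbitrarily many scales, so that no Taylor approximation of the $\pi_i$ is accurate enough. We start from a scale at which the $f_i$ are locally constant and enlarge the cubes on which they can be replaced by nilsequences. Two things could go wrong. First, the complexity could grow at each step. This is prevented by our main lemma, Lemma \ref{mainlemma}, which reduces nilsequences of arbitrary complexity to nilsequences of bounded complexity. Second, errors could accumulate. They do not, because the error is cubic in the increments of a martingale whose increments are square summable.

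Section \ref{sec:tame} collects facts on equidistribution. In Section \ref{sec:reduction} we derive the theorems from the main lemma. The spaces $\V_i$ are constructed in Section \ref{sec:spaces}, and the proof of the main lemma is completed in Section \ref{sec:main}.\\

{\bf Notation.} We use an ultrapower with respect to a non-principal ultrafilter on $\mathbb N$, and write $\st$ for the standard part. Objects are standard unless they are called internal or taken from a starred set. Internal cubes carry normalized Loeb measure. A bounded Loeb measurable function is almost everywhere the standard part of an internal function with the same bound, and we use one letter for both. All $\sigma$-algebras are complete, and $f\perp\mathcal F$ means $\E[f|\mathcal F]=0$. Constants implied by $\lesssim$, $\approx$ and $O(\cdot)$ are standard. If $\PP$ is a space of functions containing $1$, then $\PP^j$ is the span of the products of $j$ of its elements. We write $\g=\g^{(1)}\supset\g^{(2)}\supset\cdots$ for the lower central series. A \emph{rational} subgroup of $G$ is a closed connected subgroup $H$ in which $\Gamma_H=H\cap\Gamma$ is a lattice. A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subset\Z$.

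\section{Equidistribution of tame orbits}\label{sec:tame}

A \emph{window} is an internal cube $B=m_0+r[0,1]^d$ with $m_0$ finite, such that either $r$ is infinitesimal or $B$ is standard. We call $v\in[0,1]^d$ the \emph{position} of the point $m_0+rv$. An internal function on $B$ is \emph{slow} if it and all its derivatives in $v$ of standard order are finite. It is \emph{tame} if it has the form $\lambda\Psi(m,p)$, where $\lambda\in\ns\R$, the internal parameter $p$ is finite, and $\Psi$ is analytic near $\st(B)\times\{\st p\}$. Treating ratios of the scalars $\lambda$ as parameters, we see that tame functions form an algebra over $\ns\R$. It is closed under differentiation. For vector-valued maps these terms refer to the coordinates.

\begin{lem}\label{tame}
A nonzero tame function can be written as $\psi=\kappa\psi_0$, where $\kappa\in\ns\R$ and $\psi_0$ is slow, with standard part a nonzero analytic function of $v$. If $r$ is infinitesimal, this function is a polynomial. If moreover $B\subset\ns Q$ and $\psi\in\ns\PP$, for a finite-dimensional space $\PP$ of functions analytic near a compact set $Q$, then its degree is bounded in terms of $\PP$ and $Q$.
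\end{lem}

\begin{proof}
By \cite[Lemma 4.12]{DD}, for small $h$ and $(m,p)$ near any given point,
\[
\Psi(m+h,p)=\sum_{|\alpha|\le N}c_\alpha(m,p)\,h^\alpha u_\alpha(h,m,p),
\]
where $c_\alpha,u_\alpha$ are analytic and the $u_\alpha$ do not vanish. If $r$ is infinitesimal, put $m=m_0$, $h=rv$ and $\kappa=\lambda\max_\alpha|c_\alpha|r^{|\alpha|}$. The degree bound follows from compactness of $Q$ and of the unit sphere of $\PP$. If $B$ is standard, then $\kappa=\lambda\max_\alpha|c_\alpha(m,p)|$ works in a standard neighborhood of each standard $m\in B$. Finitely many such neighborhoods cover $B$, and their values of $\kappa$ are comparable by the identity theorem.
\end{proof}

In particular, a tame function that is finite on a subcube of side $\approx r$ is slow on all of $B$.

A map $g:B\to\ns G$ is \emph{equidistributed} if the law of $\st(v,g\Gamma)$ is the product of Lebesgue measure and Haar measure. The next lemma is a variant of the factorization theorem of Green and Tao \cite{GT}. See \cite{KSS} for related results on dilated curves.

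\begin{lem}\label{factor}
Let $g:B\to\ns G$ be tame.

\textup{(a)} The map $g$ is equidistributed if and only if $\eta\circ g-\eta(g(m_0))$ is not slow for any nontrivial horizontal character $\eta$.

\textup{(b)} We have $g=\epsilon h\gamma$, where $\gamma\in\ns\Gamma$ is constant, $\epsilon$ is tame and slow, and $h:B\to\ns H$ is tame and equidistributed in $H/\Gamma_H$ for some rational subgroup $H$. If $G$ has step at most $s$ and the coordinates of $g$ lie in $\ns\PP$, where $1\in\PP$, then those of $\epsilon$ and $h$ lie in $\ns\PP^s$.
\end{lem}

\begin{proof}
(a) The condition is clearly necessary. For sufficiency we induct on $\dim G$. Let $\mu_v$ be the conditional law of $\st(g\Gamma)$ given the position, and let $Z$ be the center of $G$. It suffices to test $\mu_v$ against functions that transform under $Z$ by a character. If the character is trivial or $\dim Z\ge2$, such a function descends to a nilmanifold of smaller dimension, and the induction hypothesis applies. It remains to show, when $\dim Z=1$, that almost every $\mu_v$ is $Z$-invariant.

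For some coordinate $v_j$, Lemma \ref{tame} gives $(\partial_{v_j}g)g^{-1}=\kappa X(v)$ with $\kappa$ infinite, $X$ slow, and $\st X\ne0$ almost everywhere. Translating $v_j$ by $\tau/\kappa$ shows that almost every $\mu_v$ is invariant under the flow $\exp(\tau X_0)$, where $X_0=\st X(v)$. The orbit of $y\Gamma$ under this flow equidistributes in $yL_y\Gamma/\Gamma$, where $L_y$ is the smallest rational subgroup containing $\mathrm{Ad}(y^{-1})X_0$; see \cite{Sh}. There are countably many rational subgroups. Hence, as in \cite{Lei}, for $y$ outside a countable union of proper $Z$-invariant algebraic sets, $L_y$ contains all conjugates of $X_0$. These span a nonzero ideal, so $L_y\supset Z$. By induction $\mu_v$ projects to Haar measure on $G/Z\Gamma$, so the exceptional points are $\mu_v$-null. The ergodic theorem now shows that $\mu_v$ is $Z$-invariant.

(b) Multiplying by a finite constant on the left and an element of $\ns\Gamma$ on the right, we may assume $g(m_0)=e$. Start with $H=G$ and $h=g$. Suppose that $\eta\circ h$ is slow for a nontrivial horizontal character $\eta$ of $H$. Let $j$ be maximal such that $\eta\ne0$ on $\h\cap\g^{(j)}$, and choose $X$ in this space with $\eta(X)=1$. Write $h=\exp((\eta\circ h)X)\,h'$, move the first factor into $\epsilon$, and replace $(H,h)$ by $(\ker\eta,h')$. The process terminates, and then (a) applies. For the last assertion, note that $\sum_j\ns\PP^j\otimes\g^{(j)}$ is a Lie algebra and hence a group. If $h$ lies in it, then $\eta\circ h\in\ns\PP^j$, so both factors lie in it too.
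\end{proof}

We write $\epsilon(v)$ also for the standard part of $\epsilon$. Thus the conditional law of $\st(g\Gamma)$ given $v$ is the translate of Haar measure on $H\Gamma/\Gamma$ by $\epsilon(v)$.

A \emph{tame nilsequence} on $B$ is a function $\Xi(g\Gamma)$ with $g$ tame and $\Xi$ standard and continuous. These functions form an algebra that is closed under composition with continuous maps. It contains the continuous functions of $v$, since $v/2$ can be used as a coordinate on a torus. Let $\mathrm T(B)$ be the $\sigma$-algebra they generate. By Lemma \ref{factor}(b), each of them can be written as $\Xi(v,g\Gamma)$ with $g$ tame and equidistributed.

Finally, let $p:\R^D\to G$ be a polynomial. Apply Lemma \ref{factor}(a) to $p(0)^{-1}p(R_1v_1,\dots,R_Dv_D)$ with infinite $R_j$, inside the smallest rational subgroup $L$ containing its values. It follows that the averages of $\Xi(p(\xi)\Gamma)$ over $\prod_j[0,R_j]$ converge to the integral of $\Xi$ over $p(0)L\Gamma/\Gamma$, a special case of \cite{Sh}. We call this limit the \emph{mean} and denote it by $\E_\xi$. It has two properties that we use constantly.
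\begin{itemize}
\item[(M1)] The $R_j$ may tend to infinity independently, so iterated means agree with joint means.
\item[(M2)] The mean depends only on the image of $p$, so it is unchanged by surjective polynomial substitutions.
\end{itemize}

\section{Reduction to the main lemma}\label{sec:reduction}

In Section \ref{sec:spaces} we construct the objects $\Sigma,U,I_i,\V_i$ of Theorem \ref{inverse}, together with an analytic function $b\not\equiv0$ on $U$. The spaces $\V_i$ contain the affine functions. For a window $J\subset\ns I_i$, let $\mathrm N_i(J)\subset\mathrm T(J)$ be generated by the nilsequences with $G$ of step at most $k-2$ and $g\in\ns\V_i\otimes\g$.

Call a closed dyadic cube $Q\subset U$ \emph{regular} if $b$ has no zero on $Q$ and each pair $(\pi_i,\pi_j)$ is part of an analytic coordinate system near $Q$. Fix such a cube. For a window $B=m_0+r[0,1]^l\subset\ns Q$, let $J_i$ be the cube of side $Ar$ centered at $\pi_i(m_0)$, where the constant $A$ ensures $\pi_i(B)\subset J_i$. We always take $r\le r_1$, where $r_1$ is a standard dyadic number, at most the side of $Q$ and so small that $J_i\subset\ns I_i$. Put
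\[
\Lambda_B(f_1,\dots,f_k)=\frac1{|B|}\int_B\prod_if_i\circ\pi_i,
\]
and define $\Lambda_Q$ by the same formula.

\begin{lem}\label{mainlemma}
Let $f_i$ be $\mathrm T(J_i)$-measurable with $|f_i|\le1$.

\textup{(a)} The value of $\Lambda_B(f_1,\dots,f_k)$ does not change if any $f_i$ is replaced by $\E[f_i|\mathrm N_i(J_i)]$.

\textup{(b)} For every $\delta>0$ there is $C$, independent of $B$ and the $f_i$, with the following property. If $r$ is infinitesimal and $|\Lambda_B(f_1,\dots,f_k)|\ge\delta$, then there are internal nilsequences $\chi_i=\Xi_i(g_i\Gamma_i)$ of complexity at most $C$, with $g_i\in\ns\V_i^C\otimes\g_i$, such that $|\Lambda_B(f_1,\chi_2,\dots,\chi_k)|\ge C^{-1}$.
\end{lem}

\subsection{A filtration by scales}
A \emph{scale} is a number $r=2^{-a}\le r_1$ with $a\in\ns{\mathbb N}$. A \emph{piecewise nilsequence at scale $r$} is an internal function that on each dyadic cube $J$ of side $r$ equals either $0$ or $\Xi\big((\lambda_J\Psi(x,p_J))\Gamma\big)$. Here $G/\Gamma$, the continuous function $\Xi$ and the $\g$-valued map $\Psi$ are standard and independent of $J$, and $\Psi$ is analytic near a compact set $K$ with $J\times\{p_J\}\subset\ns K$. Finite sums of such functions form an algebra. It contains the bounded internal functions that are constant on each $J$.

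On each of the cubes $I_i$ and $Q$, let $\T_r$ be the $\sigma$-algebra generated by the piecewise nilsequences at the scales $2^{-j}r$ with $j$ standard. Then $\T_r$ decreases as $r$ increases, and $\T_r=\T_{r/2}$. We need three facts about bounded functions.
\begin{itemize}
\item[(T1)] If $f$ is $\T_r$-measurable, then so is $f\circ\pi_i$.
\item[(T2)] If $f_i\perp\T_r$, $j\ne i$, and $X$ is $\T_r$-measurable on $Q$, then $\int_QX\,(f_i\circ\pi_i)(f_j\circ\pi_j)=0$ for every $f_j$.
\item[(T3)] If $r$ is infinitesimal and $f_i$ is internal and $\T_r$-measurable, then $f_i|_{J_i}$ is $\mathrm T(J_i)$-measurable for almost every dyadic $B\subset\ns Q$ of side $r$.
\end{itemize}
To see (T1), compose a piecewise nilsequence at scale $r'$ with an analytic submersion. The result is a piecewise nilsequence at scale $2^{-j}r'$, except on the cubes whose images meet the grid of side $r'$. These have total measure $O(2^{-j})$. For (T2), pass to coordinates $(x_i,x_j,y)$ and absorb the Jacobian into $X$. By the same argument we may assume that $X$ is a piecewise nilsequence in these coordinates. For every $(x_j,y)$ it is then a piecewise nilsequence in $x_i$, so the integral in $x_i$ is infinitesimal. Property (T3) is clear for piecewise nilsequences. It follows in general by approximating in $L^1$ with summable errors and applying the Borel--Cantelli lemma.

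\begin{proof}[Proof of Theorem \ref{inverse}]
By taking the ultraproduct of a sequence of counterexamples, it suffices to show for internal $|f_i|\le1$ that
\begin{equation}\label{char}
f_j\perp\mathrm N_j(I_j)\text{ for some }j\quad\Longrightarrow\quad\int_Uw\prod_if_i\circ\pi_i=0.
\end{equation}
Indicators of regular cubes span a dense subspace of $L^1(U)$, so we may work with $\Lambda_Q$. By transfer of the density of step functions, there is a scale $r_0$ such that all $f_i$ are $\T_{r_0}$-measurable. For $r_0\le r\le r_1$ write
\[
E_r=\E[\,\cdot\,|\T_r],\qquad\lambda(r)=\Lambda_Q(E_rf_1,\dots,E_rf_k),\qquad e(r)=\sum_i\|E_rf_i\|_2^2.
\]
We will show that $\lambda$ is constant.

Let $r<r'$ and expand $\lambda(r)$ using $E_rf_i=E_{r'}f_i+d_i$. Terms with one or two factors $d_i$ vanish by (T1) and (T2). By the Cauchy--Schwarz inequality and pairwise transversality, a term containing $d_a,d_b,d_c$ is $O(\|d_a\|_2\|d_b\|_2\|d_c\|_2)$. Therefore
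\begin{equation}\label{cubic}
|\lambda(r)-\lambda(r')|\lesssim(e(r)-e(r'))^{3/2}.
\end{equation}

Now cut the scales in $[r_0,r_1]$ into a nonempty lower set $\mathcal R^-$ and a nonempty upper set $\mathcal R^+$, not necessarily internal. The monotone nets of projections $E_r$ have strong limits $E^-$ and $E^+$ at the two sides of the cut. We claim that
\begin{equation}\label{nojump}
\Lambda_Q(E^-f_1,\dots,E^-f_k)=\Lambda_Q(E^+f_1,\dots,E^+f_k).
\end{equation}
If $\mathcal R^-$ has a largest element, then $E^-=E^+$. Otherwise $\mathcal R^-$ consists of infinitesimals. Suppose that \eqref{nojump} fails. After telescoping and relabeling, we find internal $|f_i'|\le1$ such that
\begin{itemize}
\item each $f_i'$ is $\T_r$-measurable for all $r\in\mathcal R^-$,
\item $f_1'\perp\T_r$ for all $r\in\mathcal R^+$, and
\item $|\Lambda_Q(f_1',\dots,f_k')|\ge2\delta$ for some standard $\delta>0$.
\end{itemize}
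Take $C$ from Lemma \ref{mainlemma}(b). Let $\beta(r)$ be the internal average, over dyadic $B\subset\ns Q$ of side $r$, of
\[
\sup_{\chi_2,\dots,\chi_k}|\Lambda_B(f_1',\chi_2,\dots,\chi_k)|,
\]
where the $\chi_i$ range over the internal family described in that lemma. By (T3) and the lemma, $\beta(r)\ge\delta/2C$ for all $r\in\mathcal R^-$. As $\mathcal R^-$ has no largest element, overspill gives the same inequality for some $r\in\mathcal R^+$. For this $r$ choose near-maximizers internally, and define $X$ on each $B$ as $\prod_{i\ge2}\chi_i\circ\pi_i$ times a suitable unimodular constant. Then $\int_QX\,(f_1'\circ\pi_1)\ne0$. By the Arzel\`a--Ascoli theorem, $X$ is a uniform limit of finite sums of piecewise nilsequences at scale $r$. This contradicts (T2) and proves \eqref{nojump}.

Given $\eta>0$, divide the scales into $O(1/\eta)$ consecutive classes according to the value of $\lfloor e(r)/\eta\rfloor$. By \eqref{cubic}, $\lambda$ varies by $O(\eta^{3/2})$ within each class. By \eqref{nojump} it does not jump between classes. Hence $|\lambda(r_0)-\lambda(r_1)|\lesssim\eta^{1/2}$, and so $\lambda(r_0)=\lambda(r_1)$.

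Since $\mathrm N_j(I_j)\subset\T_{r_1}$, it remains to show that for $\T_{r_1}$-measurable functions, $\Lambda_Q$ is unchanged when $f_j$ is replaced by $\E[f_j|\mathrm N_j(I_j)]$. We may assume that the $f_i$ are piecewise nilsequences at a standard scale $\rho$. Divide $Q$ into standard windows $B$ of side $r$. For all but a fraction $O(r/\rho)$ of them, each $f_i$ is a tame nilsequence on $J_i$. On the standard cube $J_j$, the conditional expectations with respect to $\mathrm N_j(J_j)$ and $\mathrm N_j(I_j)$ agree. Apply Lemma \ref{mainlemma}(a) and let $r\to0$.
\end{proof}

\subsection{Recurrence}
By the theorem of Furstenberg and Katznelson \cite{FK}, there is $N=N(\varepsilon,k)$ such that every subset of $[N]^k=\{1,\dots,N\}^k$ of density at least $\varepsilon/4$ contains points $u,u+ae_1,\dots,u+ae_k$ with $a\ge1$. Hence every $\Phi:\Z^k\to[0,1]$ satisfies
\begin{equation}\label{FK}
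\E_{a\in[N]}\E_{u\in[N]^k}\prod_i\Phi(u+ae_i)\ge c_0\big(\E_{u\in[N]^k}\Phi(u)-\varepsilon/2\big),
\end{equation}
where $c_0=(\varepsilon/4)^kN^{-k-1}$.

\begin{proof}[Proof of Theorem \ref{main-n}]
Suppose that the theorem fails with $c=c_0\varepsilon/8$. An ultraproduct of counterexamples gives an internal indicator function $f$ with $\int f\ge\varepsilon$, such that $\int\prod_if(\varphi_i(x,t))\,dx\le c$ for all small $t$ whose coordinates are positive and not infinitesimal.

Let $x_*\in(0,1)^n\setminus\Sigma$ and $m_*=(x_*,0)$. We will show for every sufficiently small cube $K$ centered at $x_*$ that
\begin{equation}\label{local}
\liminf_{\tau\to0}\ \E_{t\in[0,\tau]^{l-n}}\int_K\prod_if(\varphi_i(x,t))\,dx\ge c_0\int_K(f-\varepsilon/2),
\end{equation}
where $\tau$ is standard. By Vitali's theorem, finitely many disjoint such cubes cover $[0,1]^n$ up to measure $\varepsilon/4$. The right-hand sides then sum to at least $2c$, a contradiction.

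Let $I\subset[0,1]^n\cap\bigcap_iI_i$ be a cube centered at $x_*$. Take $K$ of side $\rho$ so small that $B=K\times[0,\rho]^{l-n}$ lies in $U$ and is mapped into $I$ by every $\varphi_i$. By \eqref{char} we may replace $f$ in \eqref{local} by $\E[f|\mathrm T(I)]$. Both sides are continuous in $f\in L^1$, uniformly in $\tau$. So we may assume $f(x)=\Xi(x,g(x)\Gamma)$, where $0\le\Xi\le1$ is continuous and $g$ is tame and equidistributed on $I$.

Apply Lemma \ref{factor}(b) to $(g\circ\varphi_i)_i:B\to\ns G^k$ and put $Y_m=\epsilon(m)H\Gamma^k/\Gamma^k$. By continuity, the left-hand side of \eqref{local} equals
\[
\int_K\int_{Y_{(x,0)}}\prod_i\Xi(x,z_i)\,dz\,dx.
\]
At $t=0$ all the maps $g\circ\varphi_i$ are equal to $g$. Since $g$ is equidistributed and $Y_m$ is compact and depends continuously on $m$, the set $Y_{(x,0)}$ contains the diagonal of $(G/\Gamma)^k$. Therefore $Y_{(x,0)}=H'\Gamma^k/\Gamma^k$ for a conjugate $H'$ of $H$ that is rational and contains the diagonal of $G^k$. By (M2), for all $a\ge1$ and $u\in\Z^k$ the inner integral is
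\[
\E_{\xi\in\h',\,\zeta\in\g}\prod_i\Phi_{\xi,\zeta}(u+ae_i),\qquad\Phi_{\xi,\zeta}(u)=\Xi\Big(x,\big(\zeta+\textstyle\sum_ju_j\xi_j\big)\Gamma\Big).
\]
By \eqref{FK} this is at least $c_0(\int_{G/\Gamma}\Xi(x,\cdot)-\varepsilon/2)$. Integrating over $K$ gives \eqref{local}.
\end{proof}

\section{Construction of the spaces of phases}\label{sec:spaces}

In this section we construct the spaces $\V_i$ and prove Lemma \ref{mainlemma}(a). We begin with a stable version of Abel's method of elimination, for which see \cite{PePi}.

\begin{lem}\label{abel}
Let $\PP$ be a finite-dimensional space of functions analytic near a point of $M$, and fix $i$. There are a connected neighborhood $U'$ of this point and analytic functions $a\not\equiv0$ on $\pi_i(U')$ and $b\not\equiv0$ on $U'$ with the following property. For every closed cube $I\subset\{a\ne0\}$ there is a finite-dimensional space $\mathcal W$ of functions analytic near $I$ such that the next statement holds.

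Let $Q\subset\{b\ne0\}$ be compact and let $B\subset\ns Q$ be a window with $J_i\subset\ns I$. Let $\theta_j$ be tame on $J_j$ and let $P\in\ns\PP$. If $P+\sum_j\theta_j\circ\pi_j$ is slow on $B$, then $\theta_i$ is the sum of an element of $\ns{\mathcal W}$ and a slow function.
\end{lem}

\begin{proof}
Take $i=1$. Let $U'$ be a product of open cubes in coordinates $(x,y)$ with $\pi_1=x$, and let $\mathbb K$ be the field of quotients of analytic functions on $U'$. Fix a basis $(P_e)$ of $\PP$. Let $\mathcal M$ be the $\mathbb K$-vector space whose basis consists of symbols $c_e$ and $\theta_j^\alpha$. These stand for constants and for $(\partial^\alpha\theta_j)\circ\pi_j$, and vector fields act on $\mathcal M$ by the product and chain rules. Let $\mathcal M_N$ be spanned by the $c_e$ and the $\theta_j^\alpha$ with $|\alpha|\le N$. Let $\mathcal S_N\subset\mathcal M_N$ be spanned by the derivatives of order at most $N$ of
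\[
S=\sum_eP_ec_e+\sum_j\theta_j^0,
\]
and let $\mathcal S=\bigcup_N\mathcal S_N$.

For $j'\ne j$, every coordinate vector field on $\R^n$ has a lift through $\pi_j$, with coefficients in $\mathbb K$, that annihilates $\pi_{j'}$. Let $|\alpha|=N\ge k-1$. Applying $N$ such lifts to $S$ and using each $j'\ne j$ at least once, we obtain $\theta_j^\alpha$ modulo $\mathcal M_{N-1}$. Hence $\mathcal M_N=\mathcal S_N+\mathcal M_{k-2}$. As $\mathcal M_{k-2}$ has finite dimension, so does $\mathcal M/\mathcal S$, and
\begin{equation}\label{order}
\mathcal S\cap\mathcal M_N=\mathcal S_N\quad\text{for all large }N.
\end{equation}

The substitution $\theta_1=1$, $\theta_2=-1$, with everything else zero, shows that $\theta_1^0\notin\mathcal S$. Choose a finite set $\mathsf B\ni0$ of multi-indices such that the $\theta_1^\beta$ with $\beta\in\mathsf B$ form a basis for the span of all $\theta_1^\alpha$ in $\mathcal M/\mathcal S$. Thus
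\[
\theta_1^\alpha-\sum_{\beta\in\mathsf B}a_{\alpha\beta}\theta_1^\beta\in\mathcal S.
\]
Differentiating in $y$ shows that the $a_{\alpha\beta}$ depend only on $x$. Put $\mathcal D_\alpha=\partial^\alpha-\sum_\beta a_{\alpha\beta}\partial^\beta$, and fix $N>\max_{\mathsf B}|\beta|$ satisfying \eqref{order}. For $|\alpha|\le N$, the expression $\mathcal D_\alpha\theta_1$ is then a $\mathbb K$-linear combination of derivatives of $S$ of order at most $N$. Let $b$ be a common denominator of the coefficients in these combinations, and let $a$ be a common denominator of these $a_{\alpha\beta}$.

Coordinate derivatives commute on $\mathcal M/\mathcal S$, so the linear system
\begin{equation}\label{system}
\partial_cz_\beta=\sum_{\beta'\in\mathsf B}a_{\beta+e_c,\beta'}z_{\beta'}\qquad(\beta\in\mathsf B,\ 1\le c\le n)
\end{equation}
is integrable. It has a unique solution near $I$ with any prescribed value at one point. For each solution, the linear map $\theta_1^\beta\mapsto z_\beta$ commutes with differentiation, so $z_\beta=\partial^\beta z_0$ and $\mathcal D_\alpha z_0=0$. Let $\mathcal W$ be spanned by these functions $z_0$ and the polynomials of degree at most $N$.

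Under the hypothesis of the lemma, $\mathcal D_\alpha\theta_1=O(r^{-N})$ on $\pi_1(B)$ for $|\alpha|\le N$. This set contains a cube $J'$ of side $\approx r$. After subtracting some $z_0$, we may assume that the $\partial^\beta\theta_1$ with $\beta\in\mathsf B$ vanish at the center of $J'$. They satisfy \eqref{system} up to $O(r^{-N})$, so they are $O(r^{-N})$ on $J'$ by Gr\"onwall's inequality. Hence so are all derivatives of $\theta_1$ of order $N$. After subtracting a Taylor polynomial, $\theta_1$ is finite on $J'$, and therefore slow on $J_1$.
\end{proof}

Let $D=D(k)$ be the degree bound that appears in the proof below. Let $\V_{i,0}$ be the space of affine functions. For $0\le j<k-2$, apply Lemma \ref{abel} for each $i$ with
\[
\PP_j=\Big(\sum_{i'}\V_{i',j}\circ\pi_{i'}\Big)^D,
\]
and put $\V_{i,j+1}=\V_{i,j}+\mathcal W$. Finally put $\V_i=\V_{i,k-2}$. This construction is local. At each stage we cover the open set where $\PP_j$ is defined by countably many sets $U'$, and add the zero sets of their functions $a$ to $\Sigma$. We then cover the points that are not mapped into these zero sets by countably many neighborhoods on which all $\V_{i,j+1}\circ\pi_i$ are defined. So $\Sigma$ is null, and all stages can be carried out near any $m_*$ with all $\pi_i(m_*)\notin\Sigma$. This determines $U$ and the $I_i$. We let $b$ be the product of the finitely many functions $b$ used near $m_*$.

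\begin{proof}[Proof of Lemma \ref{mainlemma}\textup{(a)}]
By multilinearity it suffices to prove
\begin{equation}\label{goal-a}
|\Lambda_B(f_1,\dots,f_k)|\lesssim\min_i\|\E[f_i|\mathrm N_i(J_i)]\|_1.
\end{equation}
By approximation we may assume $f_i=\Xi_i(u,g_i\Gamma_i)$, where $u$ is the position in $J_i$ and $g_i$ is tame and equidistributed. Factor $g=(g_i\circ\pi_i)_i=\epsilon h\gamma$ in $G=\prod_iG_i$ by Lemma \ref{factor}. Then
\begin{equation}\label{modelform}
\Lambda_B(f_1,\dots,f_k)=\int_{[0,1]^l}\int_{H/\Gamma_H}\prod_i\Xi_i\big(\ell_i(v),\epsilon_i(v)h_i\Gamma_i\big)\,dh\,dv,
\end{equation}
where $\ell_i(v)$ is the standard part of the position of $\pi_i(m_0+rv)$ in $J_i$. We claim that
\begin{equation}\label{onto}
H\to G_i\times G_j\text{ is onto whenever }i\ne j.
\end{equation}
Suppose that $\eta_i\circ g_i\circ\pi_i+\eta_j\circ g_j\circ\pi_j$ is slow up to a constant, for horizontal characters $\eta_i,\eta_j$. Restricting to the fiber of $\pi_j$ through the center of $B$ and using Lemma \ref{tame}, we see that $\eta_i\circ g_i$ is slow up to a constant. Thus $\eta_i=0$, and likewise $\eta_j=0$. So $(g_i\circ\pi_i,g_j\circ\pi_j)$ is equidistributed, which gives \eqref{onto}.

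The group $N_i=H\cap G_i$ is rational, and it is normal in $G_i$ by \eqref{onto}. Averaging $\Xi_i$ over $N_i$-orbits does not change \eqref{modelform}. It replaces $f_i$ by its conditional expectation given $\st(u,g_iN_i\Gamma_i)$. So \eqref{goal-a} follows if this map is $\mathrm N_i(J_i)$-measurable. We pass to the quotients $G_i/N_i$ and assume from now on that
\begin{equation}\label{trivial}
\h\cap\g_i=0\quad\text{for all }i.
\end{equation}
It suffices to show that $G_i$ has step at most $k-2$, and that $g_i\in\ns\V_i\otimes\g_i$ after multiplication on the left by a slow tame map.

Let $X_j\in\g_i$ be given for each $j\ne i$. By \eqref{onto}, $X_j$ lifts to an element of $\h$ whose $j$th component vanishes. An iterated commutator of these $k-1$ lifts lies in $\h\cap\g_i$ and is therefore zero. Hence $G_i$ has step at most $k-2$.

Let $0=\z_0\subset\dots\subset\z_{k-2}=\g$ be the upper central series. Property \eqref{trivial} passes to each quotient $\g/\z_j$, that is, $\g_i\cap(\h+\z_j)\subset\z_j$. Indeed, if $X$ lies in this intersection, then by induction
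\[
[X,\g]=[X,\h]\subset\g_i\cap(\h+\z_{j-1})\subset\z_{j-1}.
\]

We now show by induction on $j$ that, after slow tame left multiplications, the coordinates of each $g_i$ modulo $\z_{k-2-j}$ lie in $\ns\V_{i,j}$. This is trivial for $j=0$. To pass from $j$ to $j+1$, work modulo $\z_{k-3-j}$, so that $\z=\z_{k-2-j}$ is the center. Write $g_i=\theta_i+\tilde g_i$, where $\theta_i$ is central and $\tilde g_i$ takes values in a linear complement of the center of $\g_i$. The coordinates of $\tilde g_i$ lie in $\ns\V_{i,j}$.

By \eqref{trivial}, any linear functional on the center of $\g_i$ extends to a functional $\lambda$ on $\g$ that vanishes on $\h$. Choose a complement $\mathfrak c$ of $\h$ such that each term of the upper central series is the sum of its intersections with $\mathfrak c$ and $\h$. Group multiplication $\mathfrak c\times\h\to G$ is triangular with respect to that series. So it is bijective, and its inverse is a polynomial of degree bounded in terms of $k$. Let $\Phi(y)$ be the value of $\lambda$ on the $\mathfrak c$-factor of $y\in G$. Then $\Phi$ is invariant under right multiplication by $H$, and $\Phi(\theta y)=\lambda(\theta)+\Phi(y)$ for central $\theta$. With $\tilde g=(\tilde g_{i'}\circ\pi_{i'})_{i'}$, the identity $g\gamma^{-1}=\epsilon h$ gives
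\[
\Phi(\tilde g\gamma^{-1})+\sum_{i'}\lambda(\theta_{i'})\circ\pi_{i'}=\Phi(\epsilon).
\]
The right-hand side is slow. The first term is a polynomial in $\tilde g$ of degree at most some $D(k)$, so it lies in $\ns\PP_j$. By Lemma \ref{abel}, $\lambda(\theta_i)$ lies in $\ns\V_{i,j+1}$ up to a slow tame function. This holds for every coordinate of every $\theta_i$. We remove the slow parts by left multiplications with values in $\z_{k-2-j}$, which keep $\epsilon$ slow. This completes the induction.
\end{proof}

\section{The main argument}\label{sec:main}

It remains to prove Lemma \ref{mainlemma}(b). For this we need an inverse theorem for the forms \eqref{modelform} whose constants do not depend on the nilmanifolds.

Let $V$ be a finite-dimensional real vector space. A \emph{model function} on the product of a unit cube and $V$ is a function $F(u,\xi)=\Xi(u,p(u,\xi)\Gamma)$, where $p$ is a polynomial and $\Xi$ is continuous with $|\Xi|\le1$. Its \emph{order} is the larger of $\deg p$ and the step of $G$. It has \emph{complexity at most $C$} if $\deg p\le C$, $G/\Gamma$ is among the first $C$ nilmanifolds, and $\Xi$ is $C$-Lipschitz. The symbol $\E$ denotes the integral in $u$ of the mean in $\xi$.

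\begin{defi}
Let $V=V^0\oplus\dots\oplus V^s$ and $V_i=V_i^0\oplus\dots\oplus V_i^s$. A \emph{triangular system of height $s$} is a family of polynomial maps $\Pi_i:[0,1]^l\times V\to[0,1]^n\times V_i$, $1\le i\le k$, of the form
\[
\Pi_i(v,\xi)=\Big(\ell_i(v),\ \big(L_i^j\xi^j+P_i^j(v,\xi^0,\dots,\xi^{j-1})\big)_{0\le j\le s}\Big).
\]
Here the $\ell_i$ are affine submersions, the $L_i^j:V^j\to V_i^j$ are linear and onto, and $P_i^0=0$. For $i\ne i'$ we require that $(\ell_i,\ell_{i'})$ is a submersion and that each $(L_i^j,L_{i'}^j)$ is onto.
\end{defi}

Below, $(\ell_i)_i$ ranges over a fixed compact set of such tuples. The word \emph{bounded} and the notation $\gtrsim1$ refer to constants that depend only on this set, on $k,l,n,s$, and on the bounds in the hypotheses. They never depend on the dimensions of the vector spaces. A model function is \emph{simple} if it has bounded complexity, and $F$ \emph{correlates} with $\chi$ if $|\E F\bar\chi|\gtrsim1$. Boundedly many products, and polynomial substitutions of bounded degree, preserve both simplicity and bounded order.

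\begin{prop}\label{model}
Let $(\Pi_i)$ be a triangular system of bounded degree. Let the $F_i$ be model functions of bounded order, and let $W$ be simple. If
\begin{equation}\label{large}
\Big|\E\,W\prod_{i=1}^kF_i\circ\Pi_i\Big|\gtrsim1,
\end{equation}
then each $F_i$ correlates with a simple function.
\end{prop}

\subsection{Tools}
For $a=(a_1,\dots,a_q)$ put $\sigma(a)=a_1+\dots+a_q$ and
\[
\Delta_aF(y)=\prod_{\omega\in\{0,1\}^q}\mathcal C^{|\omega|}F(y+\omega\cdot a),
\]
where $\mathcal C$ is complex conjugation. If $|b_j|\le1$ and $b_j$ does not depend on $a_j$, then $q$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\Big|\E_{m,a}\Phi(m,a)\prod_jb_j(m,a)\Big|^{2^q}\le\E_{m,a^0,a^1}\prod_\omega\mathcal C^{|\omega|}\Phi(m,a^\omega),
\end{equation}
where $a^\omega=(a_1^{\omega_1},\dots,a_q^{\omega_q})$. This holds on finite boxes, and hence for means.

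\emph{Splitting.} If $W$ is simple, then for some bounded $q$ and every $\eta>0$, the function $W(m+\sigma(a))$ is uniformly within $\eta$ of a sum of $O_\eta(1)$ products $\prod_jb_j$ as in \eqref{box}. To see this, extend $\Xi$ periodically in the compact variable and regard that variable as a torus coordinate. A polynomial orbit maps parallelepipeds to Host--Kra cubes, for a filtration depending only on its degree. If $q$ exceeds the degree of the filtration, the last vertex of such a cube is a continuous function of the other vertices; see \cite[Section 6]{GT} and \cite[Section 1.6]{Tao}. Now apply the Stone--Weierstrass theorem.

\emph{The inverse theorem.} Let $|f|\le1$ be supported in $[0,1]^n$, and put $\|f\|_{U^q}^{2^q}=\iint\Delta_af(u)\,du\,da$. If $q$ is bounded and $\|f\|_{U^q}\gtrsim1$, then $f$ correlates with a simple function of $u$. This follows from \cite{GTZ}, which is the same statement for intervals in $\Z$, and hence, by a linear Freiman isomorphism, for $[N]^n$. Indeed, we may assume that $f$ is continuous and sample it on a fine grid. We find that $f$ correlates with $\Xi(p(\lfloor Nu\rfloor)\Gamma)\beta(\{Nu\})$, where $\Xi(p(\cdot)\Gamma)$ has bounded complexity and $\beta$ is a cutoff in $(0,1)^n$. Now
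\[
(x,p)\mapsto\Xi(p(\lfloor x\rfloor)\Gamma)\beta(\{x\})
\]
is a Lipschitz function on the nilmanifold $(\R^n\ltimes\mathrm{poly}(\R^n,G))/(\Z^n\ltimes\mathrm{poly}(\Z^n,\Gamma))$, and $u\mapsto(Nu,p)$ is a polynomial of bounded degree.

\emph{Dual functions.} Fix $i$. By triangularity there is a polynomial change of variables $m=(y,w)$ with $y=\Pi_im$, of bounded degree in both directions. It is affine in $v$, and the variables $v,\xi^0,\dots,\xi^{s-1}$ do not depend on the $V_i^s$-component of $y$. Extend
\[
A=W\prod_{j\ne i}F_j\circ\Pi_j
\]
by zero for $v\notin[0,1]^l$, and let the compact part of $w$ range over a bounded cube. The averages of $A(y,w)$ over growing boxes in $w$ converge in the norm $(\E|\cdot|^2)^{1/2}$, because their inner products converge by (M1). We call the limit $F_i^\sharp$ the \emph{dual function}. Up to a normalizing factor $\approx1$,
\begin{equation}\label{dual}
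\E_{y,a}F_i^\sharp(y)E(y,a)=\E_{m,a}A(m)E(\Pi_im,a)
\end{equation}
for every model function $E$, possibly with further variables $a$. By sampling $w$ at random, $F_i^\sharp$ is an $L^2$ limit of model functions of bounded order. Our estimates are uniform and pass to such limits, so we treat $F_i^\sharp$ as a model function. If \eqref{large} holds, then $\E|F_i^\sharp|^2\gtrsim1$, so \eqref{large} also holds with $F_i$ replaced by $\overline{F_i^\sharp}$.

\emph{Passing between orbits.} The next lemma makes the inverse theorem independent of the dimension. Call a polynomial $p:\R^n\times V\to G$ \emph{full} if $p(u,0)=e$ and its values do not lie in a proper rational subgroup. For almost every $u$, the mean of $\Xi(p(u,\xi)\Gamma)$ is then the integral of $\Xi$ over $G/\Gamma$. Every model function can be written with a full polynomial, by absorbing $p(u,0)$ into $\Xi$ and passing to a subgroup. This preserves bounded order. For $\xi\in V$ and a linear map $Y:\R^n\to V$ put
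\[
F_{\xi,Y}(u)=F(u,\xi+Yu).
\]
We choose the entries of $(\xi,Y)$ uniformly at random in $\ns{[0,R]}$, where $R$ is infinite.

\begin{lem}\label{transfer}
Let $F=\Xi(u,p(u,\xi)\Gamma)$ have bounded order, with $p$ full. Suppose that, with positive probability, $F_{\xi,Y}$ correlates with an internal simple function of $u$. Then there is a continuous function $\Theta$ on $[0,1]^n\times G/\Gamma$ with $|\int\Xi\overline\Theta|\gtrsim1$, such that $(u,y)\mapsto\Theta(u,y\Gamma)$ is a pointwise average of simple functions on $[0,1]^n\times\g$.
\end{lem}

\begin{proof}
Let $\eta$ be a nontrivial horizontal character, and let $P$ be the part of $\eta\circ p$ of highest degree $e\ge1$ in $\xi$. The standard part of $R^{-e}\eta(p(u,\xi+Yu))$ is $P(u,\xi'+Y'u)$, where $(\xi',Y')=\st(R^{-1}(\xi,Y))$. This is almost surely nonconstant in $u$. By Lemma \ref{factor}(a) we can therefore fix $(\xi,Y)$ such that $p_1(u)=p(u,\xi+Yu)$ is equidistributed and $F_{\xi,Y}$ correlates with a simple function $\Xi'(u,p_2(u)\Gamma')$. We may replace $\Xi'$ by its standard part.

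Factor $(p_1,p_2)=\epsilon h\gamma$ in $G\times G'$. By Lemma \ref{factor}(b), $\epsilon$ is a polynomial of bounded degree, and
\[
\Big|\int\!\!\int_{H/\Gamma_H}\Xi(u,\epsilon_1(u)h_1\Gamma)\,\overline{\Xi'(u,\epsilon_2(u)h_2\Gamma')}\,dh\,du\Big|\gtrsim1.
\]
Since $p_1$ is equidistributed, $H\to G$ is onto. Choose a linear section $\varsigma:\g\to\h$. The fiber of $H/\Gamma_H\to G/\Gamma$ over $e\Gamma$ is $H_0/\Gamma_H$, where $H_0=\{h\in H:h_1\in\Gamma\}$. Using its invariant probability measure, define
\[
\Theta(u,y\Gamma)=\int_{H_0/\Gamma_H}\Xi'\Big(u,\ \epsilon_2(u)\,\varsigma\big(\epsilon_1(u)^{-1}y\big)_2\,h_2\Gamma'\Big)\,dh.
\]
This is the average of the second function over the fiber above $\epsilon_1(u)^{-1}y\Gamma$. So $\Theta$ is well defined and continuous, and $\int\Xi\overline\Theta$ equals the preceding integral. For fixed $h$ the integrand is simple.
\end{proof}

We now prove Proposition \ref{model} by induction on $s$. The case $k=1$ is immediate for every $s$. Indeed, after fixing $w$ we find that $F_1$ correlates with $\overline{W(\cdot,w)}$ times the indicator of a convex set in $u$, and we can smooth this indicator. So assume $k\ge2$.

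\subsection{Case I: $s=0$.}
The maps $\Pi_i$ are affine. We treat $F_1$, writing it with a full polynomial $p$, and extend all $F_i$ by zero in $u$. Fix $Y:\R^n\to V_1$. For each $j\ne1$ there is a linear map $e_j:\R^n\to\R^l\times V$, with bounded first component, such that translation by $e_j(t)$ fixes $\Pi_j$ and translates $\Pi_1$ by $(t,Yt)$. In \eqref{large}, translate by $\sum_{j\ne1}e_j(t_j)$, and by enough further terms $e_2(t)$ to split $W$. Average over all these variables in $[0,\eta]^n$. This changes \eqref{large} by $O(\eta)$, and we take $\eta\gtrsim1$ small. After splitting $W$, every factor except $F_1$ omits one of the new variables. So \eqref{box} gives
\[
\E_{\xi\in V_1}\|(F_1)_{\xi,Y}\|_{U^q}^{2^q}\gtrsim1
\]
for a bounded $q$, uniformly in $Y$. By (M1) the same bound holds for the joint mean in $(\xi,Y)$, and hence for the average over an infinite box. By transfer of the inverse theorem, the hypothesis of Lemma \ref{transfer} is satisfied. Since $p$ is full, $F_1$ correlates with $\Theta(u,p(u,\xi)\Gamma)$. This is an average of simple functions, so $F_1$ correlates with one of them.

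\subsection{Case II: $s\ge1$.}
Put $T=V^s$, $T_i=V_i^s$ and $L_i=L_i^s$. We are given a set of \emph{active} indices, outside of which $F_i$ does not depend on the $T_i$-variable. We induct on the number of active indices, and for a fixed number on $k$. If no index is active, we fix the $T$-variable and obtain a system of height $s-1$.

We lower the degree by passing back and forth between two active functions. This idea comes from the seminorm smoothing of Frantzikinakis and Kuca \cite{FrK}. The use of dual functions follows Peluse \cite{Pel} and Peluse and Prendiville \cite{PP}. Here the differencing parameters become variables of a new triangular system.

Say that a function $F$ on $[0,1]^n\times V_i$ has \emph{type $q$} if
\begin{equation}\label{type}
\big|\E_{y}\E_{a\in T_i^q}\,\Delta_aF(y)\,c(y,a)\chi(y,a)\big|\gtrsim1,
\end{equation}
where $\chi$ is simple and $c$ is a model function of bounded order that does not depend on the $T_i$-component of $y$. Let $\mathsf H_q(i)$ be the assertion that \eqref{large} forces $F_i$ to have type $q$, for all data with the given $s$, $k$ and active set.

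First, $\mathsf H_q(i)$ holds for all $i$ with some bounded $q$. Indeed, for $j\ne i$ the map $L_i$ has a right inverse $e_j:T_i\to\ker L_j$. Translate by $\sum_{j\ne i}e_j(a_j)$ and by enough further terms to split $W$, and take the mean in the new variables. Then \eqref{box} gives \eqref{type} with $c=\chi=1$.

\begin{claim}\label{lower}
Let $i$ be active, let $j\ne i$, and assume $\mathsf H_q(i)$. If $q\ge1$, then $\mathsf H_{q-1}(j)$ holds. If $q=0$, then \eqref{large} forces $F_j$ to correlate with a simple function.
\end{claim}

\begin{proof}
By $\mathsf H_q(i)$, the dual function $F_i^\sharp$ has type $q$. Apply \eqref{dual} to the factor $F_i^\sharp(y+\sigma(a))$ in \eqref{type}, and lift $a$ from $T_i^q$ to $T^q$. These steps only involve surjective substitutions. After conjugating if necessary, we obtain
\[
\Big|\E_m\E_{a\in T^q}\,A(m+\sigma(a))\,(c\chi)(\Pi_im,L_ia)\prod_{e=1}^qb_e(m,a)\Big|\gtrsim1,
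\]
where the $b_e$ come from the other copies of $F_i^\sharp$, and $b_e$ does not depend on $a_e$. By \eqref{box},
\begin{equation}\label{newsystem}
\E_{m,a^0,a^1}\prod_\omega\mathcal C^{|\omega|}\Big[A(m+\sigma(a^\omega))\,(c\chi)(\Pi_im,L_ia^\omega)\Big]\gtrsim1.
\end{equation}

Enlarge $V^0$ by $T^{2q}$ and each $V_{i'}^0$ by $T_{i'}^{2q}$. The maps
\[
\Pi_{i'}'(m,a^0,a^1)=(\Pi_{i'}m,L_{i'}a^0,L_{i'}a^1)
\]
form a triangular system of height $s$. Since $\Pi_{i'}(m+t)=\Pi_{i'}m+L_{i'}t$ for $t\in T$, inequality \eqref{newsystem} is an instance of \eqref{large} for this system. The weight is the product of the copies of $W$ and $\chi$, which is simple. The functions are
\begin{align*}
F_i'(y,a^0,a^1)&=\prod_\omega\mathcal C^{|\omega|}c(y,a^\omega),\\
F_{i'}'(y,a^0,a^1)&=\Delta_{a^1-a^0}F_{i'}(y+\sigma(a^0))\qquad(i'\ne i).
\end{align*}
The index $i$ has become inactive, and inactive indices remain inactive. By induction, $F_j'$ correlates with a simple function. If $q=0$, this is the assertion.

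If $q\ge1$, change variables to $y+\sigma(a^0)$ and $a=a^1-a^0$, and fix $a^0$. We get $|\E_{y,a}\Delta_aF_j(y)\chi'(y,a)|\gtrsim1$ with $\chi'$ simple. Write $y=(\bar y,z)$ with $z\in T_j$, and $a=(a',a_q)$. With $z'=z+a_q$ we have
\[
\Delta_aF_j(y)=\Delta_{a'}F_j(\bar y,z)\,\overline{\Delta_{a'}F_j(\bar y,z')}.
\]
Use $z'$ as a variable in place of $a_q$, and fix it. The second factor does not depend on $z$, so it can serve as $c$. Hence $F_j$ has type $q-1$.
\end{proof}

Suppose that at least two indices are active. Repeated use of Claim \ref{lower} gives $\mathsf H_0(i)$ for every active $i$. Every index differs from some active one, so the case $q=0$ of the claim finishes the proof.

Suppose finally that $i$ is the only active index. Fixing $w$ in the coordinates $m=(y,w)$ gives $\mathsf H_0(i)$ directly. By Claim \ref{lower}, the proposition holds for every $j\ne i$. Fix such a $j$, and form its dual function with the $T_j$-variable included among the averaged variables. Its conjugate may replace $F_j$ in \eqref{large} without making $j$ active, so this conjugate correlates with a simple function $\chi$. By fixing the $T_j$-variable we may assume that $\chi$ does not depend on it. By \eqref{dual}, inequality \eqref{large} then holds with $\chi$ in place of $F_j$. We absorb $\chi\circ\Pi_j$ into $W$ and apply the induction hypothesis for $k-1$ functions to $F_i$. This proves Proposition \ref{model}.\qed

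\subsection{Proof of Lemma \ref{mainlemma}(b)}
Call a nilsequence on $J_i$ \emph{admissible} if it is as described in the lemma, with $C$ bounded in terms of $\delta$ and the fixed data.

We first show that if the $f_i$ are $\mathrm N_i(J_i)$-measurable and $|\Lambda_B(f_1,\dots,f_k)|\gtrsim1$, then each $f_j$ correlates on $J_j$ with an admissible nilsequence. By approximation and Lemma \ref{factor}(b), we may assume $f_i=\Xi_i(u,g_i\Gamma_i)$, where $G_i$ has step at most $k-2$ and $g_i$ is equidistributed with coordinates in $\ns\V_i^k$. In \eqref{modelform}, the coordinates of $\epsilon$ then come from a fixed finite-dimensional space. Since $r$ is infinitesimal, Lemma \ref{tame} shows that $\epsilon(v)$ is a polynomial of bounded degree. The $\ell_i$ are affine, with linear parts $A^{-1}d\pi_i(\st m_0)$, so they range over a compact set.

By (M2), the right-hand side of \eqref{modelform} equals $\E\prod_iF_i\circ\Pi_i$, where $V=\h$, $V_i=\g_i$,
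\[
F_i(u,\zeta)=\Xi_i(u,\zeta\Gamma_i),\qquad\Pi_i(v,\xi)=\big(\ell_i(v),\epsilon_i(v)\cdot\xi_i\big),
\]
and the dot is group multiplication. This is a triangular system of height $k-2$ and bounded degree. To see this, take $V^0=V_i^0=0$. For $j\ge1$ let $V^j$ be a complement of $\h\cap\g^{(j+1)}$ in $\h\cap\g^{(j)}$, and let $V_i^j$ be a complement of $\g_i^{(j+1)}$ in $\g_i^{(j)}$. Triangularity holds because $\g^{(j)}$ is central modulo $\g^{(j+1)}$. The surjectivity conditions follow from \eqref{onto} by taking iterated commutators.

By Proposition \ref{model}, $F_j$ correlates with a simple function $\chi$. By (M2), $(F_j)_{\xi,Y}$ then correlates with $\chi_{\xi,Y}$ with positive probability. Lemma \ref{transfer}, applied to the full polynomial $p(u,\zeta)=\zeta$, gives a function $\Theta$. Since $g_j$ is equidistributed, $f_j$ correlates on $J_j$ with $\Theta(u,g_j\Gamma_j)$. By transfer it correlates with $\chi'(u,g_j)$ for some internal simple $\chi'$. This nilsequence is admissible, because $u$ is affine and the coordinates of $g_j$ lie in $\ns\V_j^k$.

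Now let the $f_i$ be only $\mathrm T(J_i)$-measurable. On $\mathrm T(J_2)$-measurable functions, the functional $\psi\mapsto\Lambda_B(f_1,\psi,f_3,\dots,f_k)$ is the inner product with a function $f^\sharp$ satisfying $|f^\sharp|\lesssim1$. By Lemma \ref{mainlemma}(a), $f^\sharp$ is $\mathrm N_2(J_2)$-measurable. Moreover,
\[
\Lambda_B(f_1,f^\sharp,f_3,\dots,f_k)=\|f^\sharp\|_2^2\gtrsim1.
\]
Replace the other arguments by their conditional expectations, using Lemma \ref{mainlemma}(a) again. The first part of the proof shows that $f^\sharp$ correlates with an admissible $\chi_2$. In other words,
\[
|\Lambda_B(f_1,\chi_2,f_3,\dots,f_k)|\gtrsim1.
\]
The function $\chi_2$ is $\mathrm T(J_2)$-measurable, so we can repeat this for $f_3,\dots,f_k$ in turn.\qed

\begin{thebibliography}{99}

\bibitem{BHMP} V. Bergelson, B. Host, R. McCutcheon and F. Parreau, \emph{Aspects of uniformity in recurrence}, Colloq. Math. 84/85 (2000).

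\bibitem{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Bou} J. Bourgain, \emph{A nonlinear version of Roth's theorem for sets of positive density in the real line}, J. Analyse Math. 50 (1988).

\bibitem{CGL} X. Chen, J. Guo and X. Li, \emph{Two bipolynomial Roth theorems in $\R$}, J. Funct. Anal. 281 (2021).

\bibitem{Ch1} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, arXiv:2007.12753.

\bibitem{Ch2} M. Christ, \emph{On implicitly oscillatory quadrilinear integrals}, arXiv:2204.03780.

\bibitem{DD} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. 128 (1988).

\bibitem{DGR} P. Durcik, S. Guo and J. Roos, \emph{A polynomial Roth theorem on the real line}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{FrK} N. Frantzikinakis and B. Kuca, \emph{Joint ergodicity for commuting transformations and applications to multiple recurrence}, Invent. Math. 239 (2025).

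\bibitem{FK} H. Furstenberg and Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. 34 (1978).

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).

\bibitem{HL} M. Hsu and F. Y.-H. Lin, \emph{Smoothing inequalities for corner-type bilinear averages: geometric characterization and applications}, arXiv:2410.15791.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Trilinear compensated compactness and nonlinear geometric optics}, Ann. of Math. 142 (1995).

\bibitem{KSS} B. Kra, N. Shah and W. Sun, \emph{Equidistribution of dilated curves on nilmanifolds}, J. Lond. Math. Soc. 98 (2018).

\bibitem{Kr} B. Krause, \emph{A non-linear Roth theorem for sets of positive density}, arXiv:1901.01371.

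\bibitem{KMPW} B. Krause, M. Mirek, S. Peluse and J. Wright, \emph{Polynomial progressions in topological fields}, Forum Math. Sigma 12 (2024).

\bibitem{Lei} A. Leibman, \emph{Orbits on a nilmanifold under the action of a polynomial sequence of translations}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem{Pel} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019).

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

\bibitem{PePi} J. V. Pereira and L. Pirio, \emph{An invitation to web geometry}, Springer, 2015.

\bibitem{Sh} N. Shah, \emph{Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J. 75 (1994).

\bibitem{Sz} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. 27 (1975).

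\bibitem{Tao} T. Tao, \emph{Higher order Fourier analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
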